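\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def \Z {\mathbb Z}
\def \R {\mathbb R}
\def \Pr {\mathbb P}
\def \Ex {\mathbb E}
\def \DP {\mathbf P}
\def \F {\mathcal F}
\def \H {\mathcal H}
\def \eps {\varepsilon}
\def \one {\mathbf 1}
\def \dom {\preccurlyeq}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Random orders in stochastic domination by Bernoulli measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60G55, 60E15; Secondary 37A15, 43A07, 60K35}
\keywords{Invariant random order, multiorder, determinantal process, Fuglede--Kadison determinant, stochastic domination, amenable group.}

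\begin{abstract}
Let $Q$ be an equivariant positive contraction on $\ell^2(G)$, where $G$ is a countable group, and let $\Delta$ denote the Fuglede--Kadison determinant. Lyons and Thom conjectured that the determinantal measure with kernel $Q$ lies stochastically between the Bernoulli measures of densities $\Delta(Q)$ and $1-\Delta(I-Q)$, and that these densities are optimal. We settle the conjecture. The two bounds hold on every countable group and are realized by an invariant coupling. They are optimal for all $Q$ if and only if $G$ is amenable. The coupling is built by conditioning on the past with respect to an invariant random order, with each site inspected in many small installments.

We also find the optimal densities in general. A determinantal, or strongly Rayleigh, random subset of any countable set dominates a product measure if and only if it contains each finite set with at least the same probability. A dual criterion holds for downward FKG measures; it frees a theorem of Liggett and Steif from the assumption of an invariant order. On amenable groups the optimal density is an integral over a multiorder. We give applications to the Ising model and to the contact process on trees.
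\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: the problem and the plan of the paper}

Let $f$ be a measurable function from the circle to $[0,1]$, and let $X$ be the stationary determinantal subset of $\Z$ with kernel $\hat f(m-n)$. Lyons and Steif \cite{LyS} proved that $X$ can be coupled so as to contain an i.i.d.\ set of density $p$ if and only if $p\le\exp\int\log f$. The coupling comes from two facts about the order of the integers:
\begin{enumerate}[(1)]
\item if the sites are inspected from left to right, then, whatever has been seen before $n$, the conditional probability that $n\in X$ is at least
\begin{equation}\label{past}
\Pr\bigl(n\in X\mid k\in X\text{ for all }k<n\bigr);
\end{equation}
\item since the order is invariant, the number \eqref{past} does not depend on $n$. By Szeg\H o's theorem it equals $\exp\int\log f$.
\end{enumerate}
The lexicographic order gives the same result on $\Z^d$. Liggett and Steif \cite{LigS} used that order in a parallel way for a class of positively dependent fields on $\Z^d$, called downward FKG.

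\medskip
Consider now a countable group $G$ with unit $e$, and an operator $0\le Q\le I$ on $\ell^2(G)$ commuting with the right translations. It defines an invariant determinantal measure $\DP^Q$ on the subsets of $G$. The role of $\exp\int\log f$ is taken by the Fuglede--Kadison determinant
\[
\Delta(Q)=\exp\langle(\log Q)\delta_e,\delta_e\rangle\in[0,1].
\]
Write $\pi_p$ for the Bernoulli measure of density $p$, and $\dom$ for stochastic domination. Lyons and Thom conjectured (see \cite{LyT} and \cite[Section~5]{Ly2}) that
\begin{equation}\label{conj}
\pi_{\Delta(Q)}\ \dom\ \DP^Q\ \dom\ \pi_{1-\Delta(I-Q)},
\end{equation}
and that neither density can be improved. Monotonicity of $\DP^Q$ in $Q$ \cite{Ly1} gives weaker bounds, in which the two densities are the endpoints of the spectrum of $Q$. For sofic groups these weaker bounds are realized by invariant couplings \cite{LyT}. For amenable groups, the approximation theorem of Li and Thom \cite{LiT} shows that nothing better than \eqref{conj} can hold. To our knowledge, \eqref{conj} itself has been open, even for general amenable groups.

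The obstacle is that $G$ need not have an invariant order. Entropy theory meets the same obstacle and gets around it by making the order random. An \emph{invariant random order} is a $G$-invariant probability measure on the total orders of $G$. Such orders were introduced by Kieffer \cite{K}. Downarowicz, Oprocha, Wi\c ecek and Zhang \cite{DOWZ} developed the theory of those of type $\Z$, called \emph{multiorders}, and showed that conditioning on the random past, followed by integration over the order, recovers the classical formula for entropy. This idea is our starting point.

It does not apply to \eqref{conj} directly. With a random order, (1) survives but (2) does not: the number \eqref{past} varies from site to site, and only the mean of its logarithm has the right value. Entropy can be averaged over the order. A coupling with a Bernoulli measure needs a bound which holds at every site. Our remedy is to order not the sites, but many small installments of information about each site. The bound for a single installment is then almost independent of the order.

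\smallskip
Section~\ref{s2} sets up this partial inspection and introduces the two kinds of dependence that we can handle. We call them \emph{repulsive} and \emph{attractive}.

\smallskip
In Section~\ref{s3} we prove \eqref{conj} for every countable group, with an invariant coupling (Theorem~\ref{main} and Corollary~\ref{LT}). Neither amenability nor soficity is needed. Since multiorders exist only on amenable groups \cite{DOWZ}, here we use the order generated by i.i.d.\ labels.

\smallskip
Section~\ref{s4} contains the second main result, Theorem~\ref{crit}. For a repulsive or attractive random subset of an arbitrary countable set, the obvious necessary condition for comparison with a product measure is also sufficient. The closest earlier results are those of \cite{LyS} and \cite{LigS} for stationary fields on $\Z^d$, and that of \cite{LigS} for finite exchangeable FKG families. To schedule the installments we adapt the rate-splitting argument from multi-user information theory \cite{RU,GRUW}.

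\smallskip
In Section~\ref{s5} we compute the optimal density. In the amenable case it is given by a random past formula (Theorem~\ref{rp}), modeled on the entropy formulas of \cite{K,DOWZ}. We then show that a positive $\Delta(Q)$ is optimal exactly when the support of $Q$ generates an amenable subgroup (Theorem~\ref{opt}). So the optimality part of the conjecture is true for amenable groups and false for all others.

\smallskip
Section~\ref{s6} gives two applications to attractive fields. The plus and minus states of the Ising model on an amenable transitive graph dominate the same Bernoulli measures. The upper invariant measure of the contact process on a regular tree dominates a nontrivial Bernoulli measure in the whole supercritical phase. The Appendix verifies that downward FKG measures are attractive.

\section{Repulsive and attractive random sets}\label{s2}

Throughout, $E$ is a countable set. For $p\in[0,1]^E$ we denote by $\pi_p$ the law of the random subset of $E$ which contains each $i$ independently with probability $p_i$. For laws $\mu,\mu'$ of random subsets, $\mu\dom\mu'$ means that there is a \emph{monotone coupling}, i.e.\ a pair $X\subset X'$ with these laws. By compactness, it suffices to check this relation on finite subsets of $E$. Weak limits of monotone couplings are monotone couplings, and invariance under a permutation of $E$ also passes to weak limits.

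Let $Q$ be a positive contraction on $\ell^2(E)$, and let $Q_A$ denote its compression to $\ell^2(A)$. The \emph{determinantal measure} $\DP^Q$ is the law of the random set $X$ with $\Pr(A\subset X)=\det Q_A$ for all finite $A$. The complement $E\setminus X$ has law $\DP^{I-Q}$. See \cite{Ly1} for these facts.

\smallskip
Let $Z$ be any random subset of $E$. Give the sites \emph{marks} $U_i$, uniform on $(0,1]$ and independent of each other and of $Z$. For a finitely supported $w\in[0,1]^E$ put
\[
Z_w=\{i\in Z:U_i\le w_i\}.
\]
We regard $Z_w$ as the part of $Z$ found after inspecting the fraction $w_i$ of each site $i$. Let $\H_w$ be the sigma-algebra generated by $Z_w$ and the marks of its elements. It increases with $w$. For finite $S\subset E$ define
\[
\Phi_S(w)=\Ex\Bigl[\one_{\{S\subset Z\}}\prod_{j\in Z\setminus S}(1-w_j)\Bigr].
\]
We write $\Phi=\Phi_\varnothing$, $\Phi_i=\Phi_{\{i\}}$ and $S\cup i=S\cup\{i\}$. Thus $\Phi(w)=\Pr(Z_w=\varnothing)$. This function is affine in each variable, and $\Phi_S=(-1)^{|S|}\partial_S\Phi$, where $\partial_S=\prod_{j\in S}\partial/\partial w_j$.

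\begin{defn}\label{ra}
The random set $Z$ is \emph{repulsive} if
\begin{equation}\label{rep}
\Phi(w)\,\Phi_{S\cup i}(w)\le\Phi_S(w)\,\Phi_i(w)
\end{equation}
for all finitely supported $w\in[0,1]^E$, all finite $S$ and all $i\notin S$. It is \emph{attractive} if the reverse inequality always holds.
\end{defn}

Both properties pass to $Z\cap E'$ for $E'\subset E$. For $w\in[0,1)^E$ we have
\[
\Pr(S\subset Z\mid Z_w=\varnothing)=\frac{\Phi_S(w)}{\Phi(w)}\prod_{j\in S}(1-w_j).
\]
Hence, by continuity in $w$, we have the following reformulation:
\begin{itemize}
\item[$(*)$] $Z$ is repulsive (attractive) if and only if, for all finitely supported $w\in[0,1)^E$, all finite $S$ and all $i\notin S$, the events $\{S\subset Z\}$ and $\{i\in Z\}$ are nonpositively (nonnegatively) correlated given $Z_w=\varnothing$.
\end{itemize}

The next lemma says that the extreme case of an inspection is the one in which nothing has been found so far. It replaces the fact (1) of the introduction.

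\begin{lem}\label{step}
Suppose that $\Phi(w)>0$ and that $w'\in[0,1]^E$ is obtained from $w$ by increasing the coordinate $w_i$ by $\delta\ge0$. Put
\[
\beta=1-\frac{\Phi(w')}{\Phi(w)}=\delta\,\frac{\Phi_i(w)}{\Phi(w)}.
\]
\begin{enumerate}[a)]
\item If $Z$ is repulsive, then $\Pr(i\in Z_{w'}\setminus Z_w\mid\H_w)\le\beta$ almost surely.
\item If $Z$ is attractive, then $\Pr(i\in Z_{w'}\mid\H_w)\ge\beta$ almost surely.
\end{enumerate}
\end{lem}

\begin{proof}
Both claims are trivial on the event $\{i\in Z_w\}$. Let $i\notin S$. Then
\begin{align*}
\Pr(Z_w=S)&=\Phi_S(w)\prod_{j\in S}w_j,\\
\Pr(Z_w=S,\ i\in Z_{w'})&=\delta\,\Phi_{S\cup i}(w)\prod_{j\in S}w_j.
\end{align*}
Given either event, the marks $U_j$, $j\in S$, are independent and uniform on $(0,w_j]$. So, on $\{Z_w=S\}$, both conditional probabilities in the statement are equal to $\delta\,\Phi_{S\cup i}(w)/\Phi_S(w)$. Definition~\ref{ra} compares this number with $\beta$.
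\end{proof}

\begin{prop}\label{det}
Every determinantal set is repulsive. Moreover, if $Z$ has law $\DP^K$ with $\|K\|<1$, and $w_j\le s\le1$ for all $j$, then
\begin{equation}\label{haz}
\frac{\Phi_i(w)}{\Phi(w)}\le\gamma_i(s):=\langle K(I-sK)^{-1}\delta_i,\delta_i\rangle.
\end{equation}
\end{prop}

\begin{proof}
First let $\|K\|<1$. Denote by $W$ the finite rank operator of multiplication by $w$, and put
\[
R=I-K^{1/2}WK^{1/2},\qquad M=K^{1/2}R^{-1}K^{1/2}.
\]
Since $R\ge I-K$, the operator $M$ is well defined and positive. Expanding the product in the definition of $\Phi$, we get
\[
\Phi(w)=\sum_S(-1)^{|S|}\det K_S\prod_{j\in S}w_j=\det(I-WK)=\det R>0.
\]
If $v$ is finitely supported and $V$ is the multiplication by $v$, the same formula gives
\[
\Phi(w+v)=\det\bigl(R-K^{1/2}VK^{1/2}\bigr)=\Phi(w)\det(I-VM).
\]
Comparison of the coefficients of $\prod_{j\in S}v_j$ yields $\Phi_S(w)=\Phi(w)\det M_S$. So \eqref{rep} is Fischer's inequality $\det M_{S\cup i}\le M_{ii}\det M_S$ for positive matrices. If $W\le sI$, then $R\ge I-sK$, hence $M\le K(I-sK)^{-1}$. This is \eqref{haz}.

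If $\|K\|=1$, we obtain \eqref{rep} by applying it to $(1-\eps)K$ and letting $\eps\to0$.
\end{proof}

\begin{rem}\label{sr}
More generally, a set whose finite marginals are strongly Rayleigh is repulsive, and so is its complement. Indeed, conditioning on $Z_w=\varnothing$ amounts to imposing an external field. Strongly Rayleigh measures are closed under external fields and complementation, and they are negatively associated \cite{BBL}. So $(*)$ applies.
\end{rem}

Recall that a law is \emph{associated} if any two increasing functions of finitely many sites are nonnegatively correlated. Following \cite{LigS}, we call $Z$ \emph{downward FKG} if its law conditioned on $Z\cap A=\varnothing$ is associated whenever $A$ is finite and this event has positive probability. The following fact is proved in the Appendix.

\begin{prop}\label{dfkg}
Every downward FKG set is attractive.
\end{prop}

\section{Proof of the Lyons--Thom bounds via a random order}\label{s3}

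For a positive contraction $Q$ on $\ell^2(E)$ and $i\in E$, put
\[
\Delta_i(Q)=\exp\langle(\log Q)\delta_i,\delta_i\rangle.
\]
The exponent is the integral of the logarithm against the spectral measure of $Q$ at $\delta_i$, and it may equal $-\infty$.

\begin{thm}\label{main}
Let $Q$ be a positive contraction on $\ell^2(E)$. Let $p_i=\Delta_i(Q)$ and $q_i=1-\Delta_i(I-Q)$. There exist random sets
\[
Y\subset X\subset Y'
\]
with laws $\pi_p$, $\DP^Q$ and $\pi_q$, respectively, whose joint law is invariant under every permutation of $E$ commuting with $Q$.
\end{thm}

If $E=G$ and $Q$ commutes with the right translations, then $\Delta_i(Q)=\Delta(Q)$ for all $i$. So the theorem contains the conjectured bounds.

\begin{cor}\label{LT}
The relations \eqref{conj} hold for every countable group $G$ and every equivariant positive contraction $Q$ on $\ell^2(G)$. They are realized by a $G$-invariant coupling.
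\end{cor}

\subsection{A preparatory lemma}
A random order usually has no first element, so we cannot build a coupling site by site. Instead we start from the whole process and correct each variable according to its conditional law given the random past. This is a discrete form of the familiar embedding of a point process with bounded intensity into a Poisson process (see e.g.\ \cite{BM}).

\begin{lem}\label{couple}
Let $J$ be a countable set, $\prec$ a random total order on $J$, and $(\xi_a)_{a\in J}$ a family of $\{0,1\}$-valued random variables. Let $\F_a$ be the sigma-algebra generated by $\prec$ and the variables $\xi_b\one_{\{b\prec a\}}$, $b\in J$. Suppose that, for some constants $\beta_a\in[0,1]$,
\[
\kappa_a:=\Pr(\xi_a=1\mid\F_a)\le\beta_a\quad\text{almost surely.}
\]
Then, on an enlarged probability space, there are independent $\{0,1\}$-valued variables $\eta_a\ge\xi_a$ with $\Pr(\eta_a=1)=\beta_a$. The law of $(\xi,\eta)$ is invariant under every permutation of $J$ which preserves $\beta$ and the law of $(\prec,\xi)$.

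The same holds with $\kappa_a\ge\beta_a$ and $\eta_a\le\xi_a$.
\end{lem}

\begin{proof}
Let $V_a$, $a\in J$, be i.i.d.\ uniform on $[0,1]$ and independent of $(\prec,\xi)$. Put $\eta_a=1$ if $\xi_a=1$ or $(1-\kappa_a)V_a<\beta_a-\kappa_a$, and put $\eta_a=0$ otherwise. Let $\mathcal G_a$ be generated by $\F_a$ and all $V_b$ with $b\ne a$. Then
\[
\Pr(\eta_a=1\mid\mathcal G_a)=\kappa_a+(\beta_a-\kappa_a)=\beta_a.
\]
On the event $\{b\prec a\}$, the variables $\xi_b$ and $\kappa_b$ are $\F_a$-measurable, so $\eta_b$ is $\mathcal G_a$-measurable.

Take distinct $a_1,\dots,a_n\in J$ and let $D=\{a_1\prec\dots\prec a_n\}$. Conditioning successively on $\mathcal G_{a_n},\dots,\mathcal G_{a_1}$, we obtain
\[
\Ex\bigl[\one_D\,\eta_{a_1}\cdots\eta_{a_n}\bigr]=\Pr(D)\,\beta_{a_1}\cdots\beta_{a_n}.
\]
Summation over the $n!$ orderings shows that the $\eta_a$ are independent with the required laws. Invariance holds because the $\kappa_a$ are determined almost surely, as functions of $(\prec,\xi)$, by the law of this pair. For the last sentence of the lemma, replace $\xi_a$ by $1-\xi_a$.
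\end{proof}

\subsection{Domination of a determinantal set}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be a positive contraction and let $Z$ have law $\DP^K$. We will construct an invariant coupling of $Z$ with a set $B\supset Z$ which has a product law and satisfies
\begin{equation}\label{goal}
\Pr(i\notin B)=\Delta_i(I-K).
\end{equation}
This suffices. For $K=Q$ it gives the pair $X\subset Y'$. For $K=I-Q$ it gives, after passing to complements, the pair $Y\subset X$. We then join the two pairs relatively independently over $X$, which preserves invariance.

As $\eps\to0$, the measures $\DP^{(1-\eps)K}$ converge weakly to $\DP^K$. Also, $\Delta_i(I-(1-\eps)K)$ converges to $\Delta_i(I-K)$, by monotone convergence. Hence we may assume that $\|K\|<1$.

Fix an integer $m>(1-\|K\|)^{-1}$ and let $J=E\times\{1,\dots,m\}$. Take i.i.d.\ uniform labels $T_i$, $i\in E$, independent of $Z$ and of the marks. Order $J$ by the rule
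\[
(j,l)\prec(i,k)\iff l<k\ \text{ or }\ (l=k\text{ and }T_j<T_i).
\]
In other words, we go $m$ times through $E$ along an invariant random order. Put
\[
\xi_{(i,k)}=\one\bigl\{i\in Z,\ \tfrac{k-1}m<U_i\le\tfrac km\bigr\}.
\]
Then $i\in Z$ if and only if $\xi_{(i,k)}=1$ for some $k$.

We estimate $\kappa_{(i,k)}$. Fix the order and a finite set $F\ni i$. Define $w$ by
\[
w_j=\begin{cases}k/m&\text{if $j\in F$ and $T_j<T_i$},\\ (k-1)/m&\text{if $j\in F$ and $T_j\ge T_i$},\\0&\text{if $j\notin F$.}\end{cases}
\]
The variables $\xi_{(j,l)}$ with $j\in F$ and $(j,l)\prec(i,k)$ are $\H_w$-measurable. The event $\{\xi_{(i,k)}=1\}$ equals $\{i\in Z_{w'}\setminus Z_w\}$, where $w'$ is obtained by increasing $w_i$ by $1/m$. All coordinates of $w$ are at most $k/m$. By Lemma~\ref{step} and Proposition~\ref{det}, the conditional probability of this event, given the order and those variables, is at most
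\[
\beta_{(i,k)}:=\frac1m\,\gamma_i\Bigl(\frac km\Bigr).
\]
This number is less than $1$, and it depends neither on the order nor on $F$. Letting $F$ increase to $E$, we get $\kappa_{(i,k)}\le\beta_{(i,k)}$ from the martingale convergence theorem.

Let $\eta$ be given by Lemma~\ref{couple} and put
\[
B_m=\{i\in E:\eta_{(i,k)}=1\text{ for some }k\}.
\]
Then $Z\subset B_m$ and $B_m$ has a product law. A permutation of $E$ commuting with $K$ preserves $\beta$ and the law of $(\prec,\xi)$, so it preserves the law of $(Z,B_m)$. Since $\gamma_i$ is continuous on $[0,1]$,
\[
\Pr(i\notin B_m)=\prod_{k=1}^m\Bigl(1-\frac1m\gamma_i\Bigl(\frac km\Bigr)\Bigr)\ \xrightarrow[m\to\infty]{}\ \exp\Bigl(-\int_0^1\gamma_i(s)\,\mathrm ds\Bigr).
\]
For $0\le x<1$ we have $\int_0^1x(1-sx)^{-1}\,\mathrm ds=-\log(1-x)$. By the spectral theorem, the above limit equals $\Delta_i(I-K)$. So any weak limit point of the laws of $(Z,B_m)$ is an invariant monotone coupling satisfying \eqref{goal}.
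\end{proof}

\begin{rem}
If, in Corollary~\ref{LT}, $Q$ is invertible and $p<\Delta(Q)$, then a finite $m$ suffices. In this case a subset of $X$ with law $\pi_p$ is obtained as an equivariant function of $X$ and of independent i.i.d.\ labels. According to the recent preprint \cite{OA}, $X$ is a factor of an i.i.d.\ process, and then so is the whole coupling. We will not use this.
\end{rem}

\section{A criterion for comparison with a product measure}\label{s4}

In the previous section all sites were inspected at the same speed. By choosing the schedule of inspection more carefully, we can reach every product measure that is not excluded for a trivial reason.

\begin{thm}\label{crit}
Let $Z$ be a random subset of a countable set $E$, with law $\mu$, and let $r\in[0,1]^E$.
\begin{enumerate}[a)]
\item If $Z$ is repulsive, then $\mu\dom\pi_{1-r}$ if and only if
\[
\Pr(Z\cap A=\varnothing)\ge\prod_{i\in A}r_i\quad\text{for every finite }A\subset E.
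\]
\item If $Z$ is attractive, then $\pi_{1-r}\dom\mu$ if and only if
\[
\Pr(Z\cap A=\varnothing)\le\prod_{i\in A}r_i\quad\text{for every finite }A\subset E.
\]
\end{enumerate}
\end{thm}

Part a), applied to $E\setminus X$ and to $X$, gives the complete answer for determinantal measures. By Remark~\ref{sr}, the analogous statement holds for strongly Rayleigh measures.

\begin{cor}\label{detcrit}
Let $Q$ be a positive contraction on $\ell^2(E)$ and $p,q\in[0,1]^E$. Then
\begin{align*}
\pi_p\dom\DP^Q&\iff\det Q_A\ge\prod_{i\in A}p_i\ \text{ for all finite }A,\\
\DP^Q\dom\pi_q&\iff\det(I-Q)_A\ge\prod_{i\in A}(1-q_i)\ \text{ for all finite }A.
\end{align*}
\end{cor}

The proof of Theorem~\ref{crit} needs a lemma which involves no probability. Let $E$ be finite and let $\varphi$ be a continuous real function on a box $[a,b]=\prod_{i\in E}[a_i,b_i]$. For $w\in[a,b]$ and $A\subset E$, let $w^A$ be obtained from $w$ by raising the coordinates in $A$ to their maximal values $b_i$. A \emph{sweep} is a finite sequence
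\[
a=w(0)\le w(1)\le\dots\le w(m)=b,
\]
together with sites $i_1,\dots,i_m$ such that $w(k)$ and $w(k-1)$ agree off $i_k$. Its \emph{cost} at $i$ is
\[
c_i=\sum_{k:\,i_k=i}\bigl(\varphi(w(k))-\varphi(w(k-1))\bigr).
\]
For $t\in\R^E$ we write $t(A)=\sum_{i\in A}t_i$. The lemma below is an abstract version of rate splitting, which was devised in \cite{RU,GRUW} to avoid time-sharing between different decoding orders in a multiple access channel.

\begin{lem}\label{split}
Suppose that $\varphi(a^A)-\varphi(a)\le t(A)$ for all $A\subset E$. Then there is a sweep with $c_i\le t_i$ for all $i\in E$.
\end{lem}

\begin{proof}
We use induction on $|E|$, the case $|E|\le1$ being trivial. Let $|E|\ge2$ and fix $i\in E$. Consider the points $w\in[a,b]$ which agree with $a$ off $i$ and satisfy
\begin{equation}\label{feas}
\varphi(w^A)-\varphi(w)\le t(A)\quad\text{for all }A\subset E\setminus\{i\}.
\end{equation}
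They form a compact set containing $a$. Let $w$ be the one with the largest coordinate $w_i$. The first step of our sweep goes from $a$ to $w$.

Define $t'$ by $t'_i=t_i-(\varphi(w)-\varphi(a))$ and $t'_j=t_j$ for $j\ne i$. Then
\begin{equation}\label{feas2}
\varphi(w^A)-\varphi(w)\le t'(A)\quad\text{for all }A\subset E.
\end{equation}
For $i\notin A$ this is \eqref{feas}. For $i\in A$ it is the hypothesis, because $w^A=a^A$.

We may assume that equality holds in \eqref{feas2} for some nonempty proper subset $A_0$ of $E$. Indeed, if $w_i<b_i$, then by maximality and continuity equality holds in \eqref{feas} for some nonempty set. If $w_i=b_i$, then \eqref{feas2} gives $t'_i\ge0$, and we replace $t'_i$ by $0$. Since now $w^A=w^{A\setminus\{i\}}$, the inequalities \eqref{feas2} remain true, and $A_0=\{i\}$ gives equality.

By \eqref{feas2} and the inductive hypothesis for the coordinates in $A_0$, there is a sweep from $w$ to $w^{A_0}$ with cost at most $t'_j$ at each $j\in A_0$. For $B\subset E\setminus A_0$ we have
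\[
\varphi(w^{A_0\cup B})-\varphi(w^{A_0})\le t'(A_0\cup B)-t'(A_0)=t'(B).
\]
So, by the inductive hypothesis for the remaining coordinates, there is a sweep from $w^{A_0}$ to $b$ with cost at most $t'_j$ at each $j\notin A_0$. The first step followed by these two sweeps has cost at most $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
The conditions are necessary, because $\{Z\cap A=\varnothing\}$ is a decreasing event. In proving sufficiency we may assume that $E$ is finite. Note that $\Phi(\one_A)=\Pr(Z\cap A=\varnothing)$.

a) A set with law $\pi_{1-r}$ almost surely contains the sites with $r_i=0$, so we may discard them. Then $\Phi\ge\Phi(\one_E)>0$ on $[0,1]^E$. Apply Lemma~\ref{split} to this box, with $\varphi=-\log\Phi$ and $t_i=-\log r_i$. For the resulting sweep put
\begin{equation}\label{beta}
\beta_k=1-\frac{\Phi(w(k))}{\Phi(w(k-1))},\qquad k=1,\dots,m.
\end{equation}
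The bound on the cost says that
\[
\prod_{k:\,i_k=i}(1-\beta_k)\ge r_i\quad\text{for all }i.
\]
Let $\xi_k$ be the indicator of the event $\{i_k\in Z_{w(k)}\setminus Z_{w(k-1)}\}$. The variables $\xi_1,\dots,\xi_{k-1}$ are $\H_{w(k-1)}$-measurable. By Lemma~\ref{step}~a), we can apply Lemma~\ref{couple} to $J=\{1,\dots,m\}$ with its usual order, and we get independent $\eta_k\ge\xi_k$ with means $\beta_k$. The set
\[
B=\{i_k:\eta_k=1\}
\]
contains $Z_{w(m)}=Z$, has a product law, and omits $i$ with probability at least $r_i$. Hence $\mu\dom\pi_{1-r}$.

b) We may discard the sites with $r_i=1$. Choose $r'_i\in(r_i,1)$. For nonempty $A$ we have $\Phi(\one_A)<\prod_{i\in A}r'_i$. So there is $\theta\in(0,1)$ such that
\[
\Phi(\theta\one_A)\le\prod_{i\in A}r'_i\quad\text{for all }A\subset E.
\]
The function $\Phi$ is positive on $[0,\theta]^E$. Apply Lemma~\ref{split} to this box, with $\varphi=\log\Phi$ and $t_i=\log r'_i$. With $\beta_k$ given by \eqref{beta}, we now have
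\[
\prod_{k:\,i_k=i}(1-\beta_k)\le r'_i\quad\text{for all }i.
\]
Let $\xi_k$ be the indicator of $\{i_k\in Z_{w(k)}\}$. By Lemma~\ref{step}~b) and Lemma~\ref{couple}, there are independent $\eta_k\le\xi_k$ with means $\beta_k$. The set $\{i_k:\eta_k=1\}$ is contained in $Z$, has a product law, and omits $i$ with probability at most $r'_i$. Hence $\pi_{1-r'}\dom\mu$. It remains to let $r'$ decrease to $r$.
\end{proof}

\section{The optimal density via multiorder}\label{s5}

\subsection{A random past formula}
Let a group $G$ act transitively on $E$, and fix $o\in E$. We call a sequence of nonempty finite sets $F_n\subset E$ a \emph{F\o lner sequence} if, for every finite $W\subset E$, the proportion of $x\in F_n$ which satisfy
\begin{equation}\label{good}
go=x\ \text{ and }\ gW\subset F_n\quad\text{for some }g\in G
\end{equation}
tends to $1$. For a countable group acting on itself by right translations this is the usual notion. Such sequences also exist in every amenable, connected, locally finite transitive graph, acted on by its automorphism group.

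Let $Z$ be a repulsive or attractive random subset of $E$ with a $G$-invariant law $\mu$. Assume that
\[
f(A)=-\log\Pr(Z\cap A=\varnothing)
\]
is finite for all finite $A$. For finite $B$ and $x\notin B$ put
\[
f(x\mid B)=f(B\cup x)-f(B)=-\log\Bigl(1-\frac{\Phi_x(\one_B)}{\Phi(\one_B)}\Bigr)\ge0.
\]
For $j\neq x$, the derivative of $\Phi_x/\Phi$ in $w_j$ equals $(\Phi_x\Phi_j-\Phi\,\Phi_{\{x,j\}})/\Phi^2$. So $f(x\mid B)$ is nondecreasing in $B$ if $Z$ is repulsive, and nonincreasing if $Z$ is attractive. We extend it to infinite $B$ by monotone limits. For a total order $\prec$ on $E$, let $x^-_\prec=\{y\in E:y\prec x\}$ denote the past of $x$.

\begin{thm}\label{rp}
In the above setting, suppose that $E$ has a F\o lner sequence $(F_n)$. Let $\nu$ be any $G$-invariant probability measure on the total orders of $E$, for instance a multiorder on an amenable group $E=G$. Put
\[
c=\int f(o\mid o^-_\prec)\,\mathrm d\nu(\prec).
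\]
Then $c=\lim_nf(F_n)/|F_n|$, and for every constant $\rho\in[0,1]$ the following hold.
\begin{enumerate}[a)]
\item If $Z$ is repulsive, then $\mu\dom\pi_\rho$ if and only if $\rho\ge1-e^{-c}$.
\item If $Z$ is attractive, then $\pi_\rho\dom\mu$ if and only if $\rho\le1-e^{-c}$.
\end{enumerate}
\end{thm}

\begin{proof}
We follow the proof of Kieffer's entropy formula \cite{K}. For a finite set $F$, telescope $f(F)$ along $\prec$ and integrate:
\begin{equation}\label{chain}
f(F)=\sum_{x\in F}\int f(x\mid F\cap x^-_\prec)\,\mathrm d\nu.
\end{equation}
By invariance, $\int f(x\mid x^-_\prec)\,\mathrm d\nu=c$ for every $x$. For finite $W$ let
\[
c_W=\int f(o\mid W\cap o^-_\prec)\,\mathrm d\nu.
\]
By monotone convergence, $c_W\to c$ as $W$ increases to $E$.

If $Z$ is repulsive, each term of \eqref{chain} lies in $[0,c]$. For $F=F_n$, the terms indexed by the points satisfying \eqref{good} are at least $c_W$. Hence
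\[
c=\lim_n\frac{f(F_n)}{|F_n|}=\sup_F\frac{f(F)}{|F|}.
\]
If $Z$ is attractive, each term lies in $[c,f(\{o\})]$, and the terms indexed by the points satisfying \eqref{good} are at most $c_W$. So the same formula holds with the infimum in place of the supremum. Now a) and b) follow from Theorem~\ref{crit}.
\end{proof}

\subsection{Optimality of the Fuglede--Kadison determinant}
Let $G$ be a countable group and $Q$ a positive contraction on $\ell^2(G)$ commuting with the right translations. By Corollary~\ref{detcrit}, the largest $p$ with $\pi_p\dom\DP^Q$ is
\begin{equation}\label{pstar}
p_*(Q)=\inf_A\,(\det Q_A)^{1/|A|},
\end{equation}
where $A$ ranges over the nonempty finite subsets of $G$. The smallest $q$ with $\DP^Q\dom\pi_q$ is $1-p_*(I-Q)$.

Put $\hat Q(s)=\langle Q\delta_e,\delta_s\rangle$, and let $G_Q$ be the subgroup generated by the support of $\hat Q$. Note that $G_{I-Q}=G_Q$.

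\begin{thm}\label{opt}\hfill
\begin{enumerate}[a)]
\item If $G_Q$ is amenable, then $p_*(Q)=\Delta(Q)$.
\item If $G_Q$ is not amenable and $\Delta(Q)>0$, then $p_*(Q)>\Delta(Q)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{amen}
The bounds \eqref{conj} are optimal for all equivariant positive contractions on $\ell^2(G)$ if and only if $G$ is amenable.
\end{cor}

\begin{proof}
If $G$ is amenable, apply a) to $Q$ and $I-Q$. Otherwise choose a finite symmetric set $S$ generating a nonamenable subgroup. Let $L$ be the average of the left translation operators by the elements of $S$, and let $Q=\frac12I+\frac14L$. Then $\frac14I\le Q\le\frac34I$, and by b) neither bound is optimal.
\end{proof}

The proof of b) rests on a quantitative form of the concavity of the operator logarithm. For a finite set $A$, put
\[
\partial_Q(A)=\sum_{i\in A,\ j\notin A}|\langle Q\delta_i,\delta_j\rangle|^2.
\]

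\begin{lem}\label{gap}
For every positive contraction $Q$ on $\ell^2(E)$ and every finite $A\subset E$,
\[
\det Q_A\ge e^{\partial_Q(A)/2}\prod_{i\in A}\Delta_i(Q).
\]
\end{lem}

\begin{proof}
Both sides are limits, as $\eps\to0$, of the same expressions for $(1-\eps)Q+\eps I$. So we may assume that $Q$ is invertible. The formula $\log x=\int_0^\infty\bigl(\frac1{1+u}-\frac1{x+u}\bigr)\mathrm du$ gives
\begin{equation}\label{int}
\log\det Q_A-\sum_{i\in A}\log\Delta_i(Q)=\int_0^\infty\Tr\Bigl(\bigl((Q+u)^{-1}\bigr)_A-(Q_A+u)^{-1}\Bigr)\mathrm du.
\end{equation}
Let $B:\ell^2(E\setminus A)\to\ell^2(A)$ be the off-diagonal block of $Q$, so that $\Tr BB^*=\partial_Q(A)$. Put
\[
C=Q_A+u,\qquad D=B(Q_{E\setminus A}+u)^{-1}B^*.
\]
By the Schur complement formula, $C-D$ is positive definite and $((Q+u)^{-1})_A=(C-D)^{-1}$. Since $(I-N)^{-1}\ge I+N$ for $N=C^{-1/2}DC^{-1/2}$, we have
\[
(C-D)^{-1}-C^{-1}\ge C^{-1}DC^{-1}.
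\]
Moreover, $C\le(1+u)I$ and $D\ge(1+u)^{-1}BB^*$. So the integrand in \eqref{int} is at least $(1+u)^{-3}\partial_Q(A)$, and the integral is at least $\partial_Q(A)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{opt}]
By equivariance,
\begin{equation}\label{bd}
\partial_Q(A)=\sum_{s\in G}|\hat Q(s)|^2\,|sA\setminus A|.
\end{equation}

a) By Corollary~\ref{LT}, $p_*(Q)\ge\Delta(Q)$. The reverse inequality is contained in \cite{LiT}; we recall the short argument. Replacing $Q$ by the larger operator $(1-\eps)Q+\eps I$ and letting $\eps\to0$ at the end, we may assume that $Q\ge\eps I$. Let $(F_n)$ be a F\o lner sequence in $G_Q$, and let $P$ be the projection onto $\ell^2(F_n)$. Since $\hat Q$ is square summable, \eqref{bd} gives $\partial_Q(F_n)=o(|F_n|)$. For $k\ge1$,
\[
PQ^kP-(PQP)^k=\sum_{j=1}^{k-1}PQ^{k-j}(I-P)QP\,(PQP)^{j-1}.
\]
By the Cauchy--Schwarz inequality for the Hilbert--Schmidt norm, the trace of each summand has modulus at most $(|F_n|\,\partial_Q(F_n))^{1/2}$. Hence
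\[
\frac1{|F_n|}\Tr h(Q_{F_n})\longrightarrow\langle h(Q)\delta_e,\delta_e\rangle
\]
for all polynomials $h$, and so for all continuous $h$ on $[\eps,1]$. Taking $h=\log$ and using \eqref{pstar}, we get $p_*(Q)\le\Delta(Q)$.

b) Some finite subset $S$ of the support of $\hat Q$ generates a nonamenable subgroup $H$. By F\o lner's criterion there is $\alpha>0$ such that $\sum_{s\in S}|sA\setminus A|\ge\alpha|A|$ for all finite $A\subset H$. Splitting a set among the cosets $Hg$, we see that the same holds for all finite $A\subset G$. By \eqref{bd}, $\partial_Q(A)\ge\alpha'|A|$, where $\alpha'=\alpha\min_{s\in S}|\hat Q(s)|^2>0$. Lemma~\ref{gap} and \eqref{pstar} now give $p_*(Q)\ge e^{\alpha'/2}\Delta(Q)$.
\end{proof}

\begin{rem}
Let $G$ be amenable and $\Delta(Q)>0$. Theorem~\ref{rp} for the complement of $X$, combined with Theorem~\ref{opt}, gives for every multiorder $\nu$
\[
\log\Delta(Q)=\int\log\DP^Q\bigl(e\in X\mid e^-_\prec\subset X\bigr)\,\mathrm d\nu(\prec).
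\]
Szeg\H o-type formulas of this kind, with random orders, were obtained by Austin \cite{Au}. What we add is that this average is attained by a single coupling, at all sites simultaneously.
\end{rem}

\begin{rem}
On a nonamenable group, the coupling which realizes $p_*(Q)$ need not be invariant as constructed. The best density attainable by an invariant coupling lies between $\Delta(Q)$ and $p_*(Q)$, and we have not determined it.
\end{rem}

\section{The Ising model and the contact process}\label{s6}

Liggett and Steif \cite{LigS} showed that the plus and minus states of the ferromagnetic Ising model on $\Z^d$ dominate the same Bernoulli measures, and that this fails on a regular tree. They asked whether amenability is what separates the two cases. Ray and Spinka \cite{RS} proved that on nonamenable graphs the plus state at very low temperature dominates Bernoulli measures of high density, which the minus state cannot do. We supply the amenable half, at all temperatures. A spin configuration is identified with its set of plus spins.

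\begin{cor}
On an amenable, connected, locally finite transitive graph, the plus and minus states of the ferromagnetic Ising model, with the same coupling constant and the same constant external field, dominate the same Bernoulli measures.
\end{cor}

\begin{proof}
Both states are invariant under all automorphisms, and they give positive probability to every finite pattern. Fixing finitely many spins to be minus produces another ferromagnetic model with external fields, so both states are downward FKG by \cite{FKG}. Hence they are attractive, and Theorem~\ref{rp}~b) applies, for instance with the order given by i.i.d.\ labels.

By the DLR equations, the probabilities which the two states assign to the event that all spins in $F$ are minus differ by a factor $\exp O(|\partial F|)$, where $\partial F$ is the edge boundary. So the two limits $\lim_nf(F_n)/|F_n|$ are equal.
\end{proof}

Next, consider the contact process with infection rate $\lambda$ on a regular tree of degree at least $3$. Let $\lambda_1$ be the critical value for survival, and $\lambda_2$ the critical value for infecting a given vertex at arbitrarily large times. Let $\mu_\lambda$ be the upper invariant measure. We use three known facts:
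\begin{enumerate}[(i)]
\item $\mu_\lambda$ is downward FKG \cite{BHK};
\item $\mu_\lambda(Z\cap A=\varnothing)$ is the probability that the process started from the finite set $A$ dies out (self-duality, see \cite{Lig});
\item $\lambda_1<\lambda_2$ (Pemantle, Liggett and Stacey; see \cite[Part I, Section 4]{Lig}).
\end{enumerate}
On $\Z^d$, the upper invariant measure dominates a nontrivial Bernoulli measure for all supercritical $\lambda$. On trees this was shown for large $\lambda$ \cite{LigS}; see also \cite{BB}.

\begin{cor}
On a regular tree of degree at least $3$, for every $\lambda>\lambda_1$ there is $\rho>0$ such that $\pi_\rho\dom\mu_\lambda$.
\end{cor}

\begin{proof}
Since $\mu_\lambda$ increases with $\lambda$, by (iii) we may assume that $\lambda<\lambda_2$. By a \emph{branch at $x$} we mean the subgraph formed by the vertex $x$ and one component of its complement. Let $\theta$ be the probability that the process restricted to a branch at $x$, and started from $x$, survives.

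We claim that $\theta>0$. Otherwise the process restricted to a branch dies out from every finite initial set, because every such set can be infected from $x$ with positive probability. As $\lambda<\lambda_2$, the unrestricted process started from $x$ almost surely never infects $x$ after some integer time. From that time on it evolves separately in the branches at $x$, so it dies out. This contradicts $\lambda>\lambda_1$.

Let $A$ be a nonempty finite set, and let $\hat A$ be the smallest subtree containing it. All leaves of $\hat A$ belong to $A$, and $\hat A$ has no more vertices of degree at least $3$ than leaves. So at least $|A|/2$ vertices of $A$ have degree at most $2$ in $\hat A$. At each of them choose a branch which meets $\hat A$ only at that vertex. These branches are pairwise disjoint, so in the graphical representation the processes restricted to them are independent. By (ii),
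\[
\mu_\lambda(Z\cap A=\varnothing)\le(1-\theta)^{|A|/2}.
\]
By (i), Proposition~\ref{dfkg} and Theorem~\ref{crit}~b), we can take $\rho=1-\sqrt{1-\theta}$.
\end{proof}

\appendix
\section{Downward FKG sets are attractive}

\begin{proof}[Proof of Proposition \ref{dfkg}]
We may assume that $E$ is finite. Fix $w\in[0,1)^E$. By $(*)$, it suffices to show that the law of $Z$ conditioned on $Z_w=\varnothing$ is associated.

Let $v(A)=\Pr(Z\cap A=\varnothing)$. Association given $Z\cap A\cap B=\varnothing$, applied to the decreasing events $\{Z\cap A=\varnothing\}$ and $\{Z\cap B=\varnothing\}$, yields
\begin{equation}\label{lat}
v(A\cup B)\,v(A\cap B)\ge v(A)\,v(B).
\end{equation}
(If $v(A\cap B)=0$, both sides vanish.)

Let $D=\{i:U_i\le w_i\}$, so that $Z_w=Z\cap D$. From now on we condition on $Z_w=\varnothing$. The probability that $D=A$ is then proportional to
\[
v(A)\prod_{i\in A}w_i\prod_{i\notin A}(1-w_i).
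\]
By \eqref{lat}, this law is supported on a sublattice and satisfies the FKG lattice condition. Hence it is associated \cite{FKG}.

Given $D=A$, the set $Z$ has its original law conditioned on $Z\cap A=\varnothing$, which is associated. If $h$ is an increasing function, then $\Ex[h(Z)\mid D=A]$ is nonincreasing in $A$, because enlarging $A$ means conditioning an associated law on a decreasing event. So, for increasing $h_1$ and $h_2$, both terms on the right of
\begin{multline*}
\Cov\bigl(h_1(Z),h_2(Z)\bigr)=\Ex\bigl[\Cov(h_1(Z),h_2(Z)\mid D)\bigr]\\+\Cov\bigl(\Ex[h_1(Z)\mid D],\,\Ex[h_2(Z)\mid D]\bigr)
\end{multline*}
are nonnegative.
\end{proof}

\end{document}
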